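\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\Tw}{\mathcal{T}}

\begin{document}

\title{The complement problem for graphs in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a graph in $S^3$ is determined by its complement up to twisting along disks and annuli and a finite ambiguity, whose size is bounded in terms of the first Betti number of the graph alone. No hypothesis is made on the complement. The proof compares the planar surfaces that thin position provides for different graphs with the same complement.
\end{abstract}
\maketitle

Gordon and Luecke \cite{GL} proved that a knot is determined by its complement. They used Gabai's thin position \cite{Ga} to find a planar surface for each of two embeddings of the complement, and studied how the two surfaces meet. Links are not determined by their complements, since one can twist along a disk bounded by a component or along an annulus joining two components. Gordon \cite{Go2} showed that once the links admitting such twists are set aside, the number of links with a given complement is bounded in terms of the number of components. Connected graphs are not determined by their complements either. There are infinitely many inequivalent genus two handlebodies in $S^3$ with the same complement \cite{Mo, LL}.

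Li \cite{L1} used thin position to find a planar surface in every graph complement, and applied it in \cite{L2} to show that a sufficiently complicated regluing of the neighborhood of a graph does not give back $S^3$. If the complement has no essential sphere, disk, annulus or torus, then by a theorem of Lackenby \cite{La}, which builds on \cite{SW}, every regluing that gives $S^3$ has a meridian in a fixed set of curves whose size is bounded in terms of the genus. This cannot be iterated, because the hypothesis may be lost when a 2-handle is attached along the meridian. Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW1} allow annuli and tori. They use Li's surface to find some embedding with a short meridian, where the length bound depends on a triangulation of the complement. In this paper, we solve the complement problem for arbitrary graphs, up to an ambiguity that depends only on the genus.

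\begin{definition}\label{Dgraph}
Let $\Gamma$ be a finite graph in $S^3$, no component of which is a tree. Let $N(\Gamma)$ be a closed regular neighborhood of $\Gamma$ and $E(\Gamma)$ the closure of its complement. The \emph{genus} of $\Gamma$ is its first Betti number. We do not distinguish two graphs if a homeomorphism of $S^3$ carries the neighborhood of one to that of the other. In particular, we allow edge slides.

Let $\Gamma_0$ be a subgraph of $\Gamma$, so that $N(\Gamma)$ is the union of $N(\Gamma_0)$ and some 0- and 1-handles in $E(\Gamma_0)$. Let $A$ be a disk or an annulus properly embedded in $E(\Gamma_0)$. If we keep $N(\Gamma_0)$ and move these handles by a Dehn twist of $E(\Gamma_0)$ along $A$, we get the neighborhood of a new graph whose exterior is homeomorphic to $E(\Gamma)$. We call this operation a \emph{twist}. Two graphs are in the same \emph{twist class} if they are related by a finite sequence of twists.
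\end{definition}

\begin{theorem}\label{Tgraph}
For each $g$ there is a number $n(g)$ such that the graphs of genus $g$ in $S^3$ with any given exterior form at most $n(g)$ twist classes.
\end{theorem}

In particular, at most $n(g)$ graphs with a given exterior are unchanged by all twists, which is the analogue for graphs of Gordon's theorem. Moreover, only finitely many compact orientable irreducible 3-manifolds with nonempty boundary have a given fundamental group \cite{J, Sw}. Hence the connected graphs whose complements have a given fundamental group form finitely many twist classes. The number $n(g)$ given by our proof is very large, and we do not recover the uniqueness for knots in \cite{GL}.

Theorem~\ref{Tgraph} follows from a theorem on attaching handlebodies, which applies to connected sums of $S^1\times S^2$ as well.

\begin{definition}\label{Dfilling}
Let $X$ be a compact connected orientable 3-manifold with no sphere in its boundary. A \emph{filling} of $X$ is a union $H$ of handlebodies attached along all of $\partial X$. A \emph{meridian} of $H$ is an essential simple closed curve in $\partial X$ that bounds a disk in $H$. Fillings with the same meridians are regarded as equal. The filling is \emph{free} if $X\cup H$ is $S^3$ or a connected sum of copies of $S^1\times S^2$.

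Let $\Tw(X)$ be the group of homeomorphisms of $X$ generated by the Dehn twists along properly embedded disks and annuli. For $\tau\in\Tw(X)$, let $\tau H$ be the filling whose meridians are the images of those of $H$. Note that $X\cup\tau H\cong X\cup H$.

Given a collection $c$ of disjoint essential curves in $\partial X$, possibly empty, let $X[c]$ be obtained by attaching 2-handles along $c$ and capping off boundary spheres. Each filling of $X[c]$ induces a filling of $X$, and every filling of $X$ having the curves of $c$ as meridians arises in this way. \emph{Twist equivalence} of fillings of $X$ is the equivalence relation generated by declaring, for every $c$, every filling $H'$ of $X[c]$ and every $\tau\in\Tw(X[c])$, that $H'$ and $\tau H'$ induce equivalent fillings.
\end{definition}

\begin{theorem}\label{Tfill}
For each $g\ge 1$ there is a number $N(g)$ with the following properties. Let $X$ be as above, with $\partial X$ nonempty and of genus at most $g$. Then
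\begin{enumerate}
\item there is a set of at most $N(g)$ curves in $\partial X$ such that, for every free filling $H$, some $\tau H$ with $\tau\in\Tw(X)$ has a meridian in this set, and
\item the free fillings of $X$ form at most $N(g)^{2g}$ twist equivalence classes.
\end{enumerate}
\end{theorem}

\begin{notation}
The genus of a disconnected surface is the sum of the genera of its components. We write $|Z|$ for the number of components of $Z$, and $i(\cdot,\cdot)$ for the geometric intersection number, summed over all pairs of curves. We fix $g$ and say that a quantity is \emph{bounded} if it is at most some function of $g$. The letter $C$ denotes bounded constants, not always the same. All 3-manifolds are compact and orientable. The \emph{scars} of a disk or a handle are the two disks it leaves in the boundary after it is cut along or removed.
\end{notation}

The plan is to show that the planar surfaces of two fillings can be made to meet essentially, and that most of their arcs of intersection then lie in an $I$-bundle, in which the surfaces can be untangled by twists. The first step follows the sweepout arguments of \cite{GL, RS, BSS}. The use of arcs that are parallel in both surfaces goes back to \cite{Go1}, and untangling in an $I$-bundle is an idea from \cite{MSTW1, MSTW2}. What we add is a version of the untangling that has uniform constants and preserves any given curves. This allows us to compare all the fillings at once. We begin by recalling Li's theorem.

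\begin{definition}\label{Dtight}
Let $X$ be irreducible with incompressible boundary. Let $P$ be a connected planar surface properly embedded in $X$, with $|\partial P|\ge2$ and every boundary curve essential in $\partial X$. We say $P$ is \emph{tight} if either
\begin{enumerate}
\item $P$ is incompressible and $\partial$-incompressible, or
\item $P$ separates $X$, has a compressing disk on each side, and no compressing or $\partial$-compressing disk on one side is disjoint from such a disk on the other side.
\end{enumerate}
In the language of \cite{L1}, $P$ is essential in case (1), and is strongly irreducible and $\partial$-strongly irreducible in case (2).
\end{definition}

\begin{lemma}[Li {\cite[Theorem 3]{L1}}]\label{LLi}
Let $X$ be the exterior of a graph in $S^3$, and suppose $X$ is irreducible with nonempty incompressible boundary. Then $X$ contains a connected planar surface that is either tight or nonseparating, and all but at most one of whose boundary curves are meridians.
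\end{lemma}

We need a version in which the complement does not consist of handlebodies. The minimality argument below is an embedded form of one in \cite{La}.

\begin{lemma}\label{Lexist}
Let $M$ be $S^3$ or a connected sum of copies of $S^1\times S^2$. Let $X_0\subset M$ be a nonempty 3-dimensional submanifold, each component of which is irreducible, is not a ball, and has nonempty incompressible boundary. Let $Y$ be the closure of $M-X_0$. Then some component of $X_0$ contains a tight surface, all but at most one of whose boundary curves bound disks in $Y$.
\end{lemma}

\begin{proof}
Call a curve in $\partial X_0$ \emph{null} if it is null-homotopic in $Y$. By Dehn's lemma, a simple null curve bounds a disk in $Y$. Let $\mathcal F$ be the set of connected planar surfaces properly embedded in $X_0$ that either have exactly one boundary curve which is not null, or have only null boundary curves and are nonseparating. The hypotheses on $X_0$ imply that $\mathcal F$ contains no sphere or disk.

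Suppose $\mathcal F\neq\emptyset$ and choose $P\in\mathcal F$ with $|\partial P|$ minimal. We claim that $P$ is tight. No boundary curve is inessential in $\partial X_0$, since we could cap off an innermost one. Recall that compressions and $\partial$-compressions preserve the class of $P$ in $H_2(X_0,\partial X_0;\mathbb Z_2)$, and that a connected surface is nonseparating exactly when this class is nonzero. A compression would cut $P$ into two surfaces with fewer boundary curves, one of which is in $\mathcal F$. So $P$ is incompressible.

A $\partial$-compression replaces two boundary curves by one, or one by two. The three curves involved bound a pair of pants in $\partial X_0$, so if two of them are null, then so is the third. If two curves are replaced by one, we get a member of $\mathcal F$ with fewer boundary curves. Otherwise a curve $\gamma$ is replaced by $\gamma_1$ and $\gamma_2$, and $P$ is cut into surfaces $P_1\supset\gamma_1$ and $P_2\supset\gamma_2$, each with fewer boundary curves than $P$. If $\gamma$ is not null, then some $\gamma_j$ is not null and $P_j\in\mathcal F$. If $\gamma_1$ and $\gamma_2$ are both null, then one of the $P_j$ is in $\mathcal F$, as for a compression. In the remaining case $\gamma$ is null and neither $\gamma_j$ is. Then some $P_j$ has $\gamma_j$ as its only non-null curve, so it is in $\mathcal F$. Each case contradicts minimality, and the claim follows.

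Now attach 2-handles to $X_0$ along a maximal collection of disjoint nonparallel compressing disks for $\partial Y$ in $Y$. Let $Z$ be the result and $Y_0$ the closure of $M-Z$. Each component of $\partial Z$ is a sphere or is incompressible in $Y_0$.

Suppose some component of $\partial Z$ is not a sphere. Since $\pi_1(M)$ is free, the union of the non-sphere components has a compressing disk $\Delta$ in $M$. After surgery along the sphere components, $\Delta$ lies in $Y_0$ or in $Z$, and hence in $Z$. We may assume that $\partial\Delta$ misses the 2-handles and that $\Delta$ meets them in copies of their cores. The curve $\partial\Delta$ is nontrivial in $\pi_1(Y_0)$, and $Y$ is obtained from $Y_0$ by adding 1-handles. So $\partial\Delta$ is not null and $\Delta\cap X_0\in\mathcal F$.

Suppose instead that $\partial Z$ consists of spheres. Let $X_1$ be a component of $X_0$, and cap off the component of $Z$ containing it to get a closed manifold $M_1$. Then $X_1$ is the exterior of a graph in $M_1$. All the meridians of this graph are null, since they lie in the normal closure of the attaching curves of the 2-handles. As $M_1$ is a connected summand of $M$, either it contains a nonseparating sphere or it is $S^3$. In the first case, a nonseparating sphere transverse to the graph meets $X_1$ in a member of $\mathcal F$. In the second case, Lemma~\ref{LLi} gives either the desired surface or a member of $\mathcal F$.
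\end{proof}

From here through Lemma~\ref{Lheavy}, $X$ is connected and irreducible, and $\partial X$ is incompressible, contains no sphere, and has genus at most $g$. When curves in $\partial X$ are in minimal position, we use the standard fact that any two of their lifts to the universal cover meet at most once.

\begin{lemma}\label{Lmeet}
Let $P$ and $Q$ be tight surfaces in $X$ with $\partial P$ and $\partial Q$ in minimal position. After isotopies fixing their boundaries, $P$ and $Q$ are transverse, and all but at most four arcs of $P\cap Q$ are essential in both surfaces.
\end{lemma}

\begin{proof}
Consider first any transverse position of $P$ and $Q$ with the given boundaries. No arc of $P\cap Q$ is inessential in both surfaces. Otherwise a subarc of $\partial P$ and a subarc of $\partial Q$ would be homotopic relative to their endpoints in $X$, and hence in the incompressible surface $\partial X$, contradicting minimal position.

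Give the position the label \emph{upper} (resp.\ \emph{lower}) for $P$ if some component of $P\cap Q$ is the curve or arc in which $P$ meets a compressing or $\partial$-compressing disk lying above (resp.\ below) $P$. If $P$ is essential, there is never a label for $P$. Labels for $Q$ are defined in the same way.

We claim that if there is no label for $P$, then every component of $P\cap Q$ that is essential in $P$ is essential in $Q$. If not, choose a component $\gamma$ that is essential in $P$ and cuts off a disk $E$ from $Q$, with $E$ minimal. The other components in $E$ are inessential in both surfaces, so they are circles. Removing them by surgery along disks in $P$ turns $E$ into a compressing or $\partial$-compressing disk that meets $P$ in $\gamma$. This gives a label and proves the claim.

By tightness, the curve or arc of an upper disk cannot be isotoped in $P$ off that of a lower disk. So no position has both labels for $P$. Furthermore, two positions that differ by passing through one Morse tangency cannot have opposite labels for $P$, because their curves of intersection are isotopic in $P$ to two different level sets of a function.

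Next we construct isotopies $P_s$ and $Q_t$, with $s,t\in[0,1]$. If $P$ is essential, let $P_s=P$. Otherwise choose an upper compressing disk $D_0$, a lower compressing disk $D_1$, and an interior point $x_j$ of each $D_j$. An isotopy of $P$ supported near $D_j$ shrinks $D_j$ into a small ball about $x_j$. Running the first of these isotopies backward and then the second gives $P_s$. Define $Q_t$ in the same way. By general position, we may choose the $x_j$ off $Q$ and off the disks chosen for $Q$, and vice versa. So if the supports are thin enough, every $Q_t$ misses the balls about the $x_j$. In particular, $P_0$ has an upper compressing disk disjoint from every $Q_t$. Hence there is no lower label for $P$ when $s=0$, and similarly no upper label when $s=1$. The corresponding statements hold for $Q$ when $t=0$ and $t=1$.

Perturb this two-parameter family of pairs of surfaces to be generic, keeping it fixed near $\partial X$. As in \cite{RS}, the parameters at which the surfaces are not transverse form a finite graph in the square. Along an edge there is one Morse tangency, and at an interior vertex there are two Morse tangencies or one birth-death tangency. The labels are constant on each complementary region. Let $U_P$ be the set of points in the square all of whose adjacent regions have a label for $P$, and define $U_Q$ similarly. These sets are open.

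Suppose they cover the square. By Lebesgue's covering theorem, either a path in $U_P$ joins $s=0$ to $s=1$, or a path in $U_Q$ joins $t=0$ to $t=1$. Assume the former, and make the path transverse to the graph and disjoint from its vertices. Its label for $P$ is upper at the start and lower at the end, and it does not change across an edge. This is impossible.

So some point of the square is adjacent both to a region $\rho$ with no label for $P$ and to a region $\rho'$ with no label for $Q$. At this point, the components of the intersection that contain tangencies have at most eight endpoints in total. Thus all but at most four arcs of the position $\rho$ persist, up to isotopy in both surfaces, to the position $\rho'$. Each such arc is essential in at least one surface. By the claim applied to $\rho$ and $\rho'$, it is essential in both.
\end{proof}

A \emph{cut system} for a compact connected surface is a collection of disjoint properly embedded arcs that cuts it into a disk.

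\begin{lemma}\label{Lcut}
Let $\widehat S$ be a compact connected surface, possibly nonorientable, with $\partial\widehat S\ne\emptyset$ and $\chi(\widehat S)\ge -g$. Let $S$ be obtained by removing any number of disjoint disks from its interior. Let $a$ and $b$ be systems of $n\ge1$ and $m\ge1$ disjoint arcs properly embedded in $S$. Then there are cut systems $\kappa_a,\kappa_b\subset S$ for $\widehat S$, and a product $\phi$ of Dehn twists about two-sided curves in $S$, such that
\begin{enumerate}
\item $|\kappa_a\cap a|\le Cn$ and $|\kappa_b\cap b|\le Cm$, and
\item after an isotopy of $\widehat S$ fixing its boundary, $|\phi(\kappa_a)\cap\kappa_b|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\widehat S$ is not a disk, then $H_1(\widehat S,\partial\widehat S;\mathbb Z_2)$ is nonzero and is generated by paths in $S$ with ends in $\partial\widehat S$. Any point of $S-a$ can be joined to $\partial\widehat S$ by a path in $S$ crossing $a$ at most $n$ times. Divide a homologically nontrivial path into pieces that cross $a$ at most once, and join the division points to $\partial\widehat S$ in this way. We find that some homologically nontrivial path crosses $a$ at most $2n+1$ times. Smoothing its self-crossings so that it stays connected gives an embedded nonseparating arc. Cut along this arc, which leaves at most $3n+1$ arcs of $a$, and repeat, sliding the ends of each new arc off the earlier cuts. After $1-\chi(\widehat S)$ steps we have $\kappa_a$. We construct $\kappa_b$ in the same way, with different endpoints.

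The Dehn twists generate a subgroup of index at most two in the mapping class group of $\widehat S$ relative to its boundary. For closed surfaces this is due to Dehn and Lickorish \cite{Lic}. It passes to surfaces with boundary by the Birman exact sequence, since the group of orientation-preserving loops in a surface is generated by simple loops; see also \cite{K}.

Let $Z$ be the set of endpoints of $\kappa_a\cup\kappa_b$. The pair $(\widehat S,Z)$ has one of a bounded number of topological types. Up to homeomorphisms fixing the boundary, a cut system with ends in $Z$ is determined by the gluing pattern of the resulting disk. So for each type, these cut systems form finitely many orbits under the group generated by Dehn twists. Fix representatives of the orbits. If products of twists $\phi_a$ and $\phi_b$ carry $\kappa_a$ and $\kappa_b$ to representatives, then $\phi=\phi_b^{-1}\phi_a$ satisfies (2). The twisting curves can be isotoped into $S$.
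\end{proof}

The next lemma is the main step.

\begin{lemma}\label{Luntangle}
There is a bounded constant $C_0$ with the following property. Let $P$ and $Q$ be tight surfaces in $X$, with $p=|\partial P|$ and $q=|\partial Q|$. Let $\mu$ be a finite collection of essential simple closed curves in $\partial X$, which may be empty and may cross one another. Suppose that $i(\partial P,\mu)\le Lp$ and $i(\partial Q,\mu)\le Lq$, where $L\ge1$. Then some $\tau\in\Tw(X)$ fixes every curve of $\mu$ and satisfies
\[
i(\tau(\partial P),\partial Q)\le C_0L^2pq.
\]
\end{lemma}

\begin{proof}
Put $\partial P$, $\partial Q$ and the curves of $\mu$ in pairwise minimal position without triple points, and apply Lemma~\ref{Lmeet}. Call an arc of $P\cap Q$ \emph{good} if it is essential in both surfaces, and \emph{bad} otherwise. There are at most four bad arcs.

We first collect the good arcs into a small number of bands. Cut $P$ along the good arcs. If a piece $R$ has $k(R)$ sides coming from good arcs, then $k(R)/2-\chi(R)\ge0$, and the sum of these numbers is $-\chi(P)<p$. Unless $R$ is a rectangle, i.e.\ a disk with $k(R)=2$, we have $k(R)\le 6(k(R)/2-\chi(R))$. So at most $6p$ sides of good arcs belong to pieces other than rectangles. Call a rectangle \emph{clean} if it contains no point of $\mu$ and no endpoint of a bad arc. If $P$ is an annulus made up entirely of clean rectangles, declare one of them not to be clean. At most $Lp+8$ rectangles are not clean. So at most $6p+2(Lp+8)\le16Lp$ sides of good arcs do not belong to clean rectangles.

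It follows that a thin neighborhood in $P$ of the good arcs and the clean rectangles consists of at most $8Lp$ disjoint rectangles, which we call \emph{$P$-bands}. Each $P$-band has two opposite sides in $\partial P$, and the good arcs in it join these two sides. The bands miss $\mu$ and the bad arcs. In the same way we get at most $8Lq$ disjoint $Q$-bands.

The $P$-bands meet the $Q$-bands in the good arcs and possibly in some circles. We remove the circles by surgering the $P$-bands along innermost disks in the $Q$-bands. This does not change the boundaries of the bands or the good arcs. Now foliate each band by arcs joining its two sides in $\partial X$, so that the good arcs are leaves. This makes the union of all the bands an $I$-bundle over a graph. Hence a regular neighborhood $J$ of this union is an $I$-bundle over a compact surface $S$, which may be disconnected and nonorientable.

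The surface $\widetilde S=J\cap\partial X$ is the horizontal boundary of $J$, and it double covers $S$. It is disjoint from $\mu$, and it contains all but at most eight points of $\partial P\cap\partial Q$. The curves $\partial P$ meet $\widetilde S$ in the preimage of a system $a$ of disjoint arcs in $S$, one arc for each $P$-band. Similarly $\partial Q\cap\widetilde S$ is the preimage of a system $b$. Let $S_j$ be the components of $S$ and $\widetilde S_j$ their preimages. Suppose $S_j$ contains $n_j$ arcs of $a$ and $m_j$ arcs of $b$. Then $n_j,m_j\ge1$ and
\begin{equation}\label{Esum}
\sum_j n_jm_j\le 64L^2pq.
\end{equation}
A two-sided simple closed curve in $S$ lies under a vertical annulus in $J$, which is properly embedded in $X$. The twist along this annulus is in $\Tw(X)$, fixes $\mu$, and acts on $\widetilde S$ as the lift of the Dehn twist about the curve.

Call $S_j$ \emph{small} if a component of $\widetilde S_j$ lies in a disk in $\partial X$. In such a component, an arc of $\partial P$ and an arc of $\partial Q$ cross at most once, by minimal position. This component covers $S_j$, so $\widetilde S_j$ contains at most $4n_jm_j$ points of $\partial P\cap\partial Q$.

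Suppose $S_j$ is not small. Each curve of $\partial S_j$ lifts to two curves that are homotopic in $X$. As $\partial X$ is incompressible, either both lifts are essential in $\partial X$ or both bound disks in $\partial X$. Such disks have interiors disjoint from $\widetilde S_j$, since $S_j$ is not small. Let $V_j$ be the union of $\widetilde S_j$ and these disks, except that we leave out one pair of disks if the result would otherwise be closed. Then $V_j$ double covers a surface $\widehat S_j$ with nonempty boundary, obtained by capping off some boundary curves of $S_j$. At most two curves of $\partial V_j$ are inessential in $\partial X$, and these bound disks outside $V_j$. So $\chi(V_j)\ge\chi(\partial X)-2\ge-2g$, and $\chi(\widehat S_j)\ge-g$. The surfaces $V_j$ are pairwise disjoint, because a capping disk can contain preimages of small components only.

Apply Lemma~\ref{Lcut} to each such $S_j\subset\widehat S_j$. Let $\tau\in\Tw(X)$ be the product of the twists along vertical annuli that lift all the resulting Dehn twists. Then $\tau$ fixes $\mu$ and is the identity on $\partial X$ outside the $V_j$. Fix $j$, and let $\widetilde\kappa_a,\widetilde\kappa_b\subset\widetilde S_j$ be the preimages of the two cut systems. Each of them cuts $V_j$ into two disks. The curves $\tau(\partial P)$ meet $\partial V_j\cup\tau(\widetilde\kappa_a)$ in at most $Cn_j$ points, and $\partial Q$ meets $\partial V_j\cup\widetilde\kappa_b$ in at most $Cm_j$ points. After an isotopy of $\tau|_{V_j}$ fixing $\partial V_j$, we also have $|\tau(\widetilde\kappa_a)\cap\widetilde\kappa_b|\le C$.

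Consider the two disks into which $\tau(\widetilde\kappa_a)$ cuts $V_j$. They meet $\tau(\partial P)$ in at most $Cn_j$ arcs, and they meet $\widetilde\kappa_b$ in a bounded number of arcs. There are no closed curves, since the curves of $\partial P$ are essential. Isotope the arcs of $\tau(\partial P)$, fixing their ends, so that each crosses each arc of $\widetilde\kappa_b$ at most once. Now $\tau(\partial P)$ meets $\partial V_j\cup\widetilde\kappa_b$ in at most $Cn_j$ points. Repeat the argument in the two disks into which $\widetilde\kappa_b$ cuts $V_j$, this time with the arcs of $\partial Q$. After this isotopy, $\tau(\partial P)$ and $\partial Q$ cross at most $Cn_jm_j$ times in $V_j$.

Outside the $V_j$ nothing has changed, and every crossing there is an endpoint of a bad arc or lies over a small component. Thus $i(\tau(\partial P),\partial Q)\le 8+C\sum_j n_jm_j$, and the lemma follows from \eqref{Esum}.
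\end{proof}

We say that a curve $c\subset\partial X$ is \emph{heavy} for a tight surface $P$ if at least $|\partial P|/6g$ components of $\partial P$ are isotopic to $c$. In this case, for any collection of curves $\lambda$,
\begin{equation}\label{Eheavy}
i(c,\lambda)\le 6g\,\frac{i(\partial P,\lambda)}{|\partial P|}.
\end{equation}
The components of $\partial P$ lie in at most $3g$ isotopy classes, and $|\partial P|-1\ge|\partial P|/2$. So even after discarding one component of $\partial P$, we can find a heavy curve among the others.

\begin{lemma}\label{Lheavy}
The isotopy classes of curves that are heavy for some tight surface in $X$ form a bounded number of $\Tw(X)$-orbits.
\end{lemma}

\begin{proof}
Note that $\Tw(X)$ preserves tightness. Let $L_0=1$ and $L_j=L_{j-1}+6gC_0L_{j-1}^2$. Suppose we have tight surfaces $Q_1,\dots,Q_k$ with heavy curves $c_1,\dots,c_k$. Write $\mu_j=\{c_1,\dots,c_j\}$, with $\mu_0=\emptyset$, and suppose that
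\begin{equation}\label{Echain}
i(\partial Q_j,\mu_{j-1})\le L_{j-1}|\partial Q_j|\qquad(1\le j\le k).
\end{equation}
We claim that every tight surface can be moved by $\Tw(X)$ to a surface $P$ with
\begin{equation}\label{Enormal}
i(\partial P,\mu_k)\le L_k|\partial P|.
\end{equation}
Indeed, suppose inductively that $i(\partial P,\mu_{j-1})\le L_{j-1}|\partial P|$. Apply Lemma~\ref{Luntangle} to $P$, $Q_j$ and $\mu_{j-1}$. The resulting $\tau$ does not change the intersection number with $\mu_{j-1}$. By \eqref{Eheavy} applied to $Q_j$, we have $i(\tau(\partial P),c_j)\le6gC_0L_{j-1}^2|\partial P|$. So $i(\tau(\partial P),\mu_j)\le L_j|\partial P|$, and the claim follows.

Let $\Sigma_k$ be the subsurface filled by $\mu_k$. That is, put the curves in minimal position, take a regular neighborhood, and add the complementary disks. Starting with $k=0$, we extend the sequence as follows. If some tight surface satisfying \eqref{Enormal} has a heavy curve that cannot be isotoped into $\Sigma_k$, let $Q_{k+1}$ be this surface and $c_{k+1}$ this curve. Then \eqref{Echain} still holds. The subsurfaces $\Sigma_k$ form a strictly increasing chain of essential subsurfaces of $\partial X$, and such a chain has bounded length. So the process stops at a bounded value of $k$.

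At this point, by the claim and \eqref{Eheavy}, each orbit of heavy curves contains a curve $c\subset\Sigma_k$ with $i(c,\mu_k)\le6gL_k$. By \eqref{Eheavy} and \eqref{Echain}, the curves of $\mu_k$ cross one another a bounded number of times. So they cut $\Sigma_k$ into disks and peripheral annuli with a bounded total number of sides. Such a pattern carries only a bounded number of isotopy classes of simple closed curves that cross it at most $6gL_k$ times.
\end{proof}

To deal with compressible boundary we need one more fact. It is close to the results of \cite{MM}, and we include a proof. A \emph{complete disk system} for a compression body $W$ with $\partial_-W\neq\emptyset$ is a collection of disks that cuts $W$ into $\partial_-W\times I$, where $\partial_-W=\partial_-W\times\{0\}$.

\begin{lemma}\label{Lbody}
Let $W$ be a connected compression body, possibly a handlebody. Let $G$ be the group of isotopy classes of orientation-preserving homeomorphisms of $W$ that fix $\partial_-W$ pointwise. The twists along disks and annuli with boundary in $\partial_+W$ generate a subgroup $T$ of index at most two in $G$.
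\end{lemma}

\begin{proof}
Cut $W$ along some disjoint disks with boundary in $\partial_+W$. An isotopy of the result that fixes $\partial_-W$ and returns each scar to itself pointwise induces an element of $G$, which we call a \emph{push}. Pushes are generated by rotating one scar, which is a disk twist, and by moving one scar around a simple loop, which is a twist along an annulus running under the loop. So all pushes lie in $T$.

If $W$ is a handlebody, the kernel of $G\to\mathrm{Out}(\pi_1W)$ is generated by disk twists \cite{Lu}. Pushes realize the Nielsen transformations $x_i\mapsto x_ix_j$ and $x_i\mapsto x_jx_i$, which generate a subgroup of index at most two in $\mathrm{Out}(\pi_1W)$. So the lemma holds in this case.

Otherwise let $F_1,\dots,F_s$ be the components of $\partial_-W$. A \emph{frame} is a collection of $s$ disks that cuts $W$ into the products $F_i\times I$ and one handlebody $U$, possibly a ball. A complete disk system gives a frame: choose a disk in each $F_i\times\{1\}$ containing all the scars there, and push it into $F_i\times I$. Every frame arises in this way, and two frames arising from the same system differ by a push. Any two complete disk systems are related by disk slides \cite{Bo}, each of which replaces one disk by a disk disjoint from the system. The boundary of the new disk bounds a disk in some $F_i\times\{1\}$. Enlarging the latter to contain all the scars in $F_i\times\{1\}$, we see that the systems before and after a slide give a common frame. Hence $T$ acts transitively on frames.

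So modulo $T$, each element of $G$ fixes a given frame pointwise. Its restriction to $F_i\times I$ is isotopic to the identity relative to $F_i$ \cite{W2}. For the elements of a subgroup of index at most two, the restriction to $U$ is isotopic to a product of twists, whose disks and annuli may be chosen to miss the scars. Such an element is a product of twists and a push, so it lies in $T$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{Tfill}]
We first prove (1), and we may assume that $X$ has a free filling. Then some prime summand $X'$ of $X$ is irreducible and has nonempty boundary. Each free filling of $X$ restricts to a free filling of $X'$, since the filled manifold for $X'$ is a connected summand of that for $X$. Disks and annuli in $X'$ can be isotoped off the balls used to form the connected sum, so twists of $X'$ extend to twists of $X$. Thus we may assume that $X$ is irreducible.

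Suppose $X$ is a handlebody. A free filling gives a Heegaard splitting of a connected sum of $k$ copies of $S^1\times S^2$, where $0\le k\le g$. By Waldhausen's theorem \cite{W1} and Haken's lemma, this splitting is standard. So two free fillings with the same $k$ differ by a homeomorphism of $X$. By Lemma~\ref{Lbody}, the free fillings form at most $4(g+1)$ orbits under $\Tw(X)$, and we choose one meridian from one filling in each orbit.

Suppose $X$ is not a handlebody. Let $W$ be the characteristic compression body of $X$, see \cite{Bo}. So $\partial_+W=\partial X$, and the closure $X_0$ of $X-W$ is nonempty. The manifold $X_0$ has at most $g$ components. Each of them is irreducible, is not a ball, and has incompressible boundary of genus at most $g$. By Lemma~\ref{Lheavy}, there is a bounded set $\mathcal C$ of curves in $\partial X_0$ such that, for each component $X_1$ of $X_0$, every $\Tw(X_1)$-orbit of heavy curves meets $\mathcal C$.

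Let $H$ be a free filling of $X$, and apply Lemma~\ref{Lexist} to $X_0\subset X\cup H$, with $Y=W\cup H$. We obtain a component $X_1$ and a tight surface in $X_1$ with a heavy curve $c$ that bounds a disk in $Y$. View $W$ as $\partial X_0\times I$ with 1-handles attached. An annulus in $X_1$ whose boundary misses the feet of these handles extends vertically to an annulus in $X$. So, up to isotopy, each element of $\Tw(X_1)$ extends to an element of $\Tw(X)$ that preserves $W$. After replacing $H$ by its image under such an element, we may assume $c\in\mathcal C$.

The decomposition $W\cup H$ is a Heegaard splitting of each component of $Y$. By Casson and Gordon \cite[Lemma 1.1]{CG}, an essential curve in $\partial Y$ that bounds a disk in $Y$ also bounds a disk meeting the Heegaard surface in a single circle. So $c$ cobounds an annulus in $W$ with a curve $m\subset\partial X$ that bounds a disk in $H$. Since $c$ is nontrivial in $\pi_1(W)$, $m$ is a meridian of $H$. An innermost disk and outermost arc argument gives a complete disk system for $W$ that misses the annulus. Hence $m=c\times\{1\}$ for some description of $W$ as $\partial X_0\times I$ with at most $2g$ 1-handles attached away from $c\times\{1\}$.

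For fixed $c$, there is a bounded number of ways to distribute the feet of the 1-handles among the components of $\partial X_0-c$. Two descriptions with the same distribution differ by a homeomorphism of $W$ that fixes $\partial_-W$ and matches the two curves $c\times\{1\}$. By Lemma~\ref{Lbody}, applied to the component of $W$ containing $c$, the possible curves $m$ therefore lie in a bounded number of $\Tw(X)$-orbits. Choosing one curve from each of these orbits, for each $c\in\mathcal C$, proves (1).

For (2), let $d(X)$ be the sum of $2\,\mathrm{genus}(F)-1$ over the components $F$ of $\partial X$. So $d(X)\le2g$. We show by induction on $d(X)$ that there are at most $N(g)^{d(X)}$ classes of free fillings, where we take $N(g)\ge1$. If $d(X)=0$, then $X$ is closed and has only the empty filling. If $c$ is an essential curve in $\partial X$, then $d(X[c])<d(X)$, and $\partial X[c]$ has genus at most $g$.

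Twist equivalent fillings of $X[c]$ induce twist equivalent fillings of $X$. Indeed, any disjoint essential curves $c'$ in $\partial X[c]$ can be isotoped off the 2-handle, and then $X[c][c']=X[c\cup c']$. By (1), each free filling of $X$ is twist equivalent to one induced by a free filling of $X[c]$, where $c$ is one of at most $N(g)$ curves. So the number of classes is at most $N(g)\cdot N(g)^{d(X)-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tgraph}]
Let $X$ be the given exterior. For each graph $\Gamma$ with exterior $X$, choose a homeomorphism $E(\Gamma)\cong X$. This makes $N(\Gamma)$ a free filling of $X$. If $c$ is a collection of disjoint meridians, we may choose the spine $\Gamma$ of $N(\Gamma)$ to be dual to disks bounded by $c$. Then $X[c]=E(\Gamma_0)$ for a subgraph $\Gamma_0$, and $N(\Gamma_0)$ is a filling $H'$ of $X[c]$. A twist $\tau$ of $X[c]$ along a disk or an annulus extends to a homeomorphism $X[c]\cup H'\to X[c]\cup\tau H'$. Under this homeomorphism, the filling of $X$ induced by $\tau H'$ pulls back to the union of $N(\Gamma_0)$ and the image of the handles $N(\Gamma)\cap E(\Gamma_0)$ under $\tau^{-1}$. This is a twist in the sense of Definition~\ref{Dgraph}. So twist equivalent fillings give graphs in the same twist class, and by Theorem~\ref{Tfill} we may take $n(g)=N(g)^{2g}$.
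\end{proof}

\end{document}
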